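\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\dt}{\delta}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}

\title{The distance from almost commuting self-adjoint operators\\ to commuting ones}
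\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $n$ we give a necessary and sufficient condition for an almost commuting $n$-tuple of self-adjoint operators to be near a commuting one. The Hilbert space may be real or complex, of finite or infinite dimension. The condition amounts to the vanishing of a $K$-theory class, and the estimate has the optimal order $\dt^{1/2}$ in the norm $\dt$ of the commutators. We also obtain a sharp form of a theorem of H.~Lin on Mumford's problem. For three Hermitian matrices, the obstruction can be read from the two middle eigenvalues of the spectral localizer. For up to four real symmetric matrices there is no obstruction. Finally, we find the optimal rates for pairs of almost commuting unitary matrices and in Ogata's theorem on macroscopic observables.
\end{abstract}

\section{Introduction}

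Macroscopic observables of a quantum system have small commutators. Motivated by the theory of measurement, Mumford asked when such observables can be replaced by nearby ones which commute exactly (see \cite[Chapter 14]{Mf} and \cite{Lin24}).

To state the problem, let $H$ be a separable Hilbert space over $\F=\R$ or $\C$, possibly of finite dimension. By an \emph{$n$-tuple} we mean a list $T=(T_1,\dots,T_n)$ of bounded self-adjoint operators on $H$. Put $\|T-S\|=\max_j\|T_j-S_j\|$ and
\[
\dt(T)=\max_{i,j}\|T_iT_j-T_jT_i\|,\qquad
\Delta(T)=\inf\{\|T-S\|: S\text{ a commuting $n$-tuple on }H\}.
\]
The problem is to decide when $\Delta(T)$ is small, given that $\dt(T)$ is small.

For two complex matrices of norm at most one it always is, by Lin's theorem \cite{Lin97}. Kachkovskiy and Safarov \cite{KS} obtained the optimal bound $C\dt(T)^{1/2}$ and gave a complete answer for pairs of operators. For three matrices there are counterexamples \cite{Da,GL}. The obstructions have been analysed when the tuple approximately represents a space of dimension at most two \cite{Lo98,GL,ES}. For general $n$, the main theorem of \cite{Lin24} gives a sufficient condition. It states that $\Delta(T)<\ep$ if $H$ is complex and infinite dimensional, the $T_j$ are contractions, $\dt(T)$ is below some unspecified $\dt(n,\ep)$, and the $\ep/8$-synthetic spectrum of $T$ is within $\ep/8$ of its essential counterpart. This condition is not necessary, and it does not apply to matrices.

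We give a condition that is both necessary and sufficient. Let $\Cl_n$ be the Clifford algebra over $\F$ generated by anticommuting odd self-adjoint unitaries $\gamma_1,\dots,\gamma_n$, and put
\[
D_T(\lambda)=\sum_{j=1}^n(T_j-\lambda_j)\otimes\gamma_j\in B(H)\otimes\Cl_n,\qquad\lambda\in\R^n.
\]
Let $\Gamma^d_r$ be the $d$-skeleton of the tiling of $\R^n$ by cubes of side $r$ centred at the points of $r\Z^n$. It is empty for $d<0$. Set
\[
\kappa=2\ \text{ if }\F=\C,\qquad\kappa=4\ \text{ if }\F=\R,\qquad\Gamma_r=\Gamma_r^{\,n-\kappa}.
\]
We say that $T$ is \emph{$L$-gapped at scale $r$} if there is a map $F$ from $\Gamma_r$ to the odd self-adjoint elements of $B(H)\otimes\Cl_n$ such that, for all $\lambda,\lambda'\in\Gamma_r$,
\begin{equation}\label{gap}
\|F(\lambda)-D_T(\lambda)\|\le Lr,\qquad F(\lambda)^2\ge(r/L)^2,\qquad
\|F(\lambda)-F(\lambda')\|\le L|\lambda-\lambda'|.
\end{equation}
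No commutation relation is imposed on $F$. The condition only asks that the function $D_T$ can be perturbed to an invertible one, with bounds, over a set of codimension $\kappa$.

\begin{thm}\label{Tmain}
Let $n\in\N$ and $L\ge2n$. There is a constant $C(n,L)$ such that the following hold for every $n$-tuple $T$ and every $r>0$ with $r\ge\dt(T)^{1/2}$.
\begin{enumerate}
\item[(i)] If $\Delta(T)<r/2$, then $T$ is $L$-gapped at scale $r$.
\item[(ii)] If $T$ is $L$-gapped at scale $r$, then $\Delta(T)\le C(n,L)\,r$.
\end{enumerate}
Thus, if $\omega_L(T)$ is the infimum of those $r\ge\dt(T)^{1/2}$ at which $T$ is $L$-gapped, then
\[
\tfrac12\bigl(\omega_L(T)-\dt(T)^{1/2}\bigr)\le\Delta(T)\le C(n,L)\,\omega_L(T).
\]
\end{thm}

The constant depends neither on $H$ nor on the norms $\|T_j\|$. In particular, along any sequence of tuples with $\dt\to0$, we have $\Delta\to0$ if and only if $\omega_L\to0$. Theorem \ref{TK} expresses the criterion as the vanishing of a $K$-theory class. The exponent $1/2$ is optimal here and in the next three theorems, since $\Delta(tT)=t\Delta(T)$ and $\dt(tT)=t^2\dt(T)$ for $t>0$.

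In the situation of \cite{Lin24} one can be more precise. Write $|T-\lambda|=(\sum_j(T_j-\lambda_j)^2)^{1/2}$. Let $\sigma_r(T)$ be the set of $\lambda\in\R^n$ for which the spectral projection $1_{[0,r]}(|T-\lambda|)$ is non-zero, and let $\sigma_r^{\rm ess}(T)$ be the set where it has infinite rank.

\begin{thm}\label{Tess}
For each $n$ there are constants $R_n$ and $C_n$ with the following property. Let $T$ be an $n$-tuple and let $r>0$ satisfy $r\ge R_n\dt(T)^{1/2}$. If every point of $\sigma_r(T)$ is within $\ell^\infty$-distance $s$ of some point of $\sigma_r^{\rm ess}(T)$, then
\[
\Delta(T)\le s+C_nr.
\]
\end{thm}

Remark \ref{Rlin} derives \cite[Theorem 1.1]{Lin24} from this.

For complex triples the criterion takes a simple form. Let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices, and let $\cL_T(\lambda)=\sum_j(T_j-\lambda_j)\otimes\sigma_j$ be the spectral localizer \cite{Lo15}. Put
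\[
\nu(T)=\sup_{r>0}\ \inf_F\ \sup_{\lambda\in\Gamma^1_r}\|F(\lambda)-\cL_T(\lambda)\|,
\]
where $F$ runs over the continuous maps from the graph $\Gamma^1_r$ to the invertible self-adjoint operators on $H\otimes\C^2$. If $\dim H=d<\infty$, let $\mu_1(\lambda)\le\dots\le\mu_{2d}(\lambda)$ be the eigenvalues of $\cL_T(\lambda)$, and put
\[
\mu(T)=\sup_{\lambda\in\R^3}\dist\bigl(0,[\mu_d(\lambda),\mu_{d+1}(\lambda)]\bigr).
\]

\begin{thm}\label{Ttriple}
There is an absolute constant $C$ such that every triple $T$ on a complex Hilbert space satisfies
\[
\tfrac13\nu(T)\le\Delta(T)\le C\bigl(\nu(T)+\dt(T)^{1/2}\bigr).
\]
For matrices, the same inequalities hold with $\mu(T)$ in place of $\nu(T)$.
\end{thm}

Loring and S{\o}rensen \cite{LS} proved Lin's theorem for two real symmetric matrices. Boersema, Loring and Ruiz \cite{BLR} showed that it fails for five. They called the largest number for which it holds the \emph{Halmos number} of real matrices, and left open whether it is $2$, $3$ or $4$.

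\begin{thm}\label{Treal}
There is an absolute constant $C$ such that $\Delta(T)\le C\dt(T)^{1/2}$ for every triple on a real Hilbert space and for every quadruple of real symmetric matrices. The commuting approximants are real. In particular, the Halmos number of real matrices is $4$.
\end{thm}

There are two further consequences. Two unitary matrices with commutator of small norm $\dt$ and zero Bott index are within $C\dt^{1/2}$ of commuting unitaries (Corollary \ref{Cunit}). The earlier exponents were $2/15$ and $1/8$ \cite{DHK,He26}. Also, Ogata's theorem \cite{Og} on averages over $k$ spins holds with the optimal error $O(k^{-1/2})$ (Theorem \ref{Togata}). Herrera \cite{He24} had obtained $O(k^{-1/7})$ for two-level systems.

The proofs realize $T$ as the compression of a position operator on $\Z^n$. The connection between almost commuting matrices and localized bases comes from Hastings and Loring \cite{HL}, and our dilation is close to the joint measurement constructed in \cite{Has}. Ludewig and Thiang \cite{LT} showed that the $K$-theory of Roe algebras obstructs localized bases; see \cite{Bols} for recent work on the localization problem for Hall insulators. Our main step is a converse for an algebra which keeps track of local multiplicities. It rests on a cancellation theorem, in which the use of Hall's marriage theorem is modelled on uniformly finite homology \cite{BW,Wh}.

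Section 2 constructs the lattice model of a tuple, and Section 3 proves the cancellation theorem. Section 4 identifies the obstruction and proves Theorems \ref{Tmain} and \ref{Tess}. Section 5 treats triples, unitaries and the real case. Section 6 returns to macroscopic observables.

\section{Preliminaries}

We write $|x|$ and $|x|_\infty$ for the Euclidean and maximum norms on $\R^n$, and $Q(x,t)=\{y:|y-x|_\infty\le t\}$. Norm estimates on real Hilbert spaces may be checked after complexification. To obtain uniform constants we work with sequences of tuples.

\begin{df}
A \emph{family} is a sequence $T=(T^k)_{k\in\N}$ of $n$-tuples on Hilbert spaces $H^k$. We do not assume that $\sup_k\|T^k_j\|<\infty$. The family is \emph{admissible} if $\sup_k\dt(T^k)<\infty$. An \emph{operator} between families is a bounded sequence of operators.

We usually omit the index $k$. \emph{The words ``constant'', ``bounded'', ``bounded below'' and ``invertible'' are then always meant uniformly in $k$.} Sets, partitions and multiplicity functions may depend on $k$.

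An operator $u$ from $T$ to $T'$ is \emph{Lipschitz} if $T_j'u-uT_j$ is bounded for each $j$. Sums, products and adjoints of Lipschitz operators are Lipschitz. We write $T\sim T'$ if there is a Lipschitz unitary from $T$ to $T'$. In that case $\Delta(T^k)-\Delta(T'^k)$ is bounded.
\end{df}

\begin{df}
Let $a:\R^n\to\{0,1,2,\dots,\infty\}$ have finite support for each $k$. Let $\cH_a=\bigoplus_x\cH_a(x)$ with $\dim\cH_a(x)=a(x)$, and let $N_a$ be the commuting family whose $j$-th member acts on $\cH_a(x)$ as the scalar $x_j$. For a set $\Omega$, write $\cH_a(\Omega)=\bigoplus_{x\in\Omega}\cH_a(x)$ and $a(\Omega)=\sum_{x\in\Omega}a(x)$.

We call $N_a$ a \emph{lattice family} if $a$ is supported in $\Z^n$. A family $T$ is \emph{trivial} if $T\sim N_a$ for some lattice family. By the spectral theorem, $T$ is trivial if and only if $\sup_k\Delta(T^k)<\infty$.
\end{df}

An operator $u=(u_{xy})$ between lattice families has \emph{propagation at most $\rho$} if $u_{xy}=0$ for $|x-y|_\infty>\rho$. Splitting $u$ into diagonals gives
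\begin{equation}\label{band}
\|u\|\le(2\rho+1)^n\sup_{x,y}\|u_{xy}\|.
\end{equation}
In particular, operators of finite propagation are Lipschitz.

\begin{lem}\label{Lbasic}
{\rm(1)} Let $u$ be a Lipschitz operator from $T$ to $T'$ which is bounded below. Then $v=u(u^*u)^{-1/2}$ is a Lipschitz isometry, and with $p=vv^*$ we have
\[
T\sim pT'p,\qquad T'\sim T\oplus(1-p)T'(1-p),
\]
where compressions act on the ranges of the projections. If $u$ is invertible, then $T\sim T'$.

{\rm(2)} A Lipschitz operator between lattice families is a norm limit of operators of finite propagation.
\end{lem}

\begin{proof}
(1) The Cauchy integral formula shows that $(u^*u)^{-1/2}$ is Lipschitz. Hence $v$ and $p$ are Lipschitz, and the corners $pT_j'(1-p)$ are bounded. The assertions follow.

(2) Let $u$ go from $N$ to $N'$. Choose a real smooth function $\psi(x)=\int\hat\psi(\xi)e^{i\xi\cdot x}d\xi$ supported in $Q(0,1)$ with $\psi(0)=1$. The operator $\int\hat\psi(\xi)\,e^{i\xi\cdot N'/\rho}\,u\,e^{-i\xi\cdot N/\rho}\,d\xi$ has entries $\psi((x-y)/\rho)u_{xy}$, so its propagation is at most $\rho$. It is within $O(1/\rho)$ of $u$, because $\|e^{i\xi\cdot N'}ue^{-i\xi\cdot N}-u\|\le\sum_j|\xi_j|\,\|N_j'u-uN_j\|$.
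\end{proof}

\begin{df}\label{Dmodel}
Let $T$ be admissible and let $R>0$ be a constant. For $x\in\R^n$ put $E(x)=1_{[0,R]}(|T-x|)$. For $x\in\Z^n$ put $m(x)=\rank E(x)$. The lattice family $X=N_m$ on $\cH_m=\bigoplus_{x\in\Z^n}E(x)H$ is the \emph{lattice model} of $T$. We write $P_t(\lambda)$ for the projection onto $\cH_m(Q(\lambda,t))$.
\end{df}

\begin{lem}\label{Ldil}
There is $R_0$, depending only on $n$ and a bound for $\dt(T^k)$, such that for $R\ge R_0$ there is a Lipschitz isometry $v$ from $T$ to $X$.
\end{lem}

\begin{proof}
Fix a real smooth function $\phi$ supported in $(-1,1)$ with $\sum_{l\in\Z}\phi(t-l)^2=1$. For a self-adjoint operator $A$, define an isometry $V_A:H\to\ell^2(\Z)\otimes H$ by $V_A\xi=(\phi(A-l)\xi)_l$. If $\hat l$ denotes multiplication by $l$, then $\|\hat lV_A-V_AA\|\le1$. We claim that for every operator $A'$,
\begin{equation}\label{Vcomm}
\|(1\otimes A')V_A-V_AA'\|\le C\|[A,A']\|.
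\end{equation}
Under the Fourier transform on $\ell^2(\Z)$, the vector $V_A\xi$ becomes the function $\theta\mapsto\phi_\theta(A)\xi$, where $\phi_\theta(t)=\sum_le^{il\theta}\phi(t-l)$ and $\theta\in[0,2\pi]$. The function $e^{-i\theta t}\phi_\theta(t)$ is $1$-periodic in $t$, and each of its derivatives is bounded uniformly in $\theta$. Therefore $\phi_\theta(t)=\sum_{q\in\Z}c_q(\theta)e^{i(\theta+2\pi q)t}$ with $\sum_q|c_q(\theta)|\,|\theta+2\pi q|\le C$. Since $\|[e^{isA},A']\|\le|s|\,\|[A,A']\|$, this proves \eqref{Vcomm}.

Let $V=(1\otimes V_{T_n})\cdots(1\otimes V_{T_2})V_{T_1}:H\to\ell^2(\Z^n)\otimes H$, and let $\hat x_j$ be multiplication by $x_j$. By the two estimates above, both $(1\otimes T_j)V-VT_j$ and $\hat x_jV-VT_j$ are bounded in terms of $n$ and $\dt(T)$. So for a suitable $R_0$,
\[
\sum_{x\in\Z^n}\bigl\|\,|T-x|\,(V\xi)_x\bigr\|^2=\sum_j\|(1\otimes T_j-\hat x_j)V\xi\|^2\le(R_0/2)^2\|\xi\|^2.
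\]
Put $E=\bigoplus_xE(x)$. For $R\ge R_0$ we get $\|(1-E)V\|\le1/2$. Since $E$ commutes with each $\hat x_j$, the operator $EV:H\to\cH_m$ is Lipschitz and bounded below. Apply Lemma \ref{Lbasic}(1).
\end{proof}

From now on $R\ge R_0$, the isometry $v$ is as in Lemma \ref{Ldil}, and $p=vv^*$. Thus $T$ is, up to $\sim$, a summand of $X$. The next lemma shows that a sparse part of $X$ is in turn a summand of $T$.

\begin{lem}\label{Lsparse}
There is a constant $M$ with the following property. Let $G\subset\R^n$ be a finite set whose points are more than $M$ apart in $|\cdot|_\infty$. Put $g(x)=\rank E(x)$ for $x\in G$, and $g=0$ elsewhere. Then $T\sim N_g\oplus T'$ for some family $T'$.
\end{lem}

\begin{proof}
The operators $(X_j-x_j)vE(x)$ are bounded uniformly in $x\in\R^n$. So there is a constant $t$ with $\|(1-P_t(x))vE(x)\|\le1/8$ for all $x$. Choose $p'$ of propagation at most $\rho$ with $\|p-p'\|\le1/8$, and let $M=2(t+\rho)$. Define
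\[
w:\cH_g=\bigoplus_{x\in G}E(x)H\to\cH_m,\qquad w\xi=\sum_{x\in G}P_t(x)v\xi_x.
\]
The summands lie over disjoint cubes. Hence $w$ is Lipschitz and $\frac78\|\xi\|\le\|w\xi\|\le\|\xi\|$.

The vectors $(1-p')P_t(x)v\xi_x$ also lie over disjoint cubes. They have norm at most $\frac14\|\xi_x\|$, because $(1-p)v=0$. Thus $\|(1-p)w\|\le3/8$, and $\|v^*w\xi\|=\|pw\xi\|\ge\frac12\|\xi\|$. Apply Lemma \ref{Lbasic}(1) to $v^*w$.
\end{proof}

\section{Cancellation of commuting summands}

In this section all multiplicity functions are supported in $\Z^n$.

\begin{df}
Write $a\prec g$ if there is an integer constant $C$ such that $a(x)\le C\max_{y\in Q(x,C)}g(y)$ for all $x$. This relation is transitive, and $a,a'\prec g$ implies $a+a'\prec g$.

A \emph{bounded partition} is a partition of $\Z^n$ into sets of bounded diameter. Its \emph{$\rho$-boundary} is the set of $x\in\Z^n$ such that $Q(x,\rho)$ meets more than one of these sets.
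\end{df}

We first show that a commuting summand which makes a family trivial is needed only near the walls of a partition.

\begin{lem}\label{Lwall}
Suppose that $T\oplus N_a$ is trivial. There is an integer $\rho\ge1$ such that $T\oplus N_{a1_\partial}$ is trivial whenever $\partial$ is the $\rho$-boundary of a bounded partition.
\end{lem}

\begin{proof}
Let $(u_1,u_2):H\oplus\cH_a\to\cH_b$ be a Lipschitz unitary from $T\oplus N_a$ to a lattice family $N_b$. By Lemma \ref{Lbasic}(2), choose $w$ of propagation at most $\rho$ with $\|w-u_2\|\le1/2$. Then $u=(u_1,w)$ is Lipschitz and invertible, with $\|u^{-1}\|\le2$.

Take a bounded partition with $\rho$-boundary $\partial$. Let $q$ be the projection of $\cH_b$ onto the orthogonal complement of $w\cH_a(\Z^n\setminus\partial)$. For each member $\Omega$ of the partition, $w$ maps $\cH_a(\Omega\setminus\partial)$ into $\cH_b(\Omega)$. Therefore $q$ leaves each $\cH_b(\Omega)$ invariant. Let $N'$ be the lattice family on $\cH_b$ which acts on $\cH_b(\Omega)$ as a chosen point of $\Omega$. Then $N'-N_b$ is bounded and $q$ commutes with $N'$.

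The operator $qu$ maps $H\oplus\cH_a(\partial)$ onto the range of $q$. It is Lipschitz from $T\oplus N_{a1_\partial}$ to the lattice family $qN'q$. For $\xi\in H\oplus\cH_a(\partial)$,
\[
\|qu\xi\|=\dist\bigl(u\xi,\,u\cH_a(\Z^n\setminus\partial)\bigr)\ge\tfrac12\|\xi\|.
\]
So it is invertible, and Lemma \ref{Lbasic}(1) applies.
\end{proof}

Next we place the walls where they carry little multiplicity.

\begin{lem}\label{Lhall}
Let $a\prec g$ and let $\rho\ge1$ be an integer. There is a bounded partition, with $\rho$-boundary $\partial$, such that $N_g\sim N_{a1_\partial}\oplus N_h$ for some $h$.
\end{lem}

\begin{proof}
Let $C$ be the constant in $a\prec g$. Put $\ell=7^nC(2C+1)^n$ and $\Lambda=2\rho\ell$. For $z\in\Lambda\Z^n$, the cube $Q(z,2\Lambda)$ contains the $\ell$ disjoint shells
\[
\{x:t-\rho<|x-z|_\infty\le t+\rho\},\qquad t=\Lambda+\rho,\ \Lambda+3\rho,\ \dots,\ 2\Lambda-\rho.
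\]
Let $S_z$ be one of least $a$-mass, and let $t_z$ be its parameter. Since $\Lambda\ge C$,
\begin{equation}\label{shell}
a(S_z)\le\frac{a(Q(z,2\Lambda))}{\ell}\le\frac{C(2C+1)^n}{\ell}\,g(Q(z,3\Lambda))=7^{-n}g(Q(z,3\Lambda)).
\end{equation}
The cubes $Q(z,t_z)$ cover $\Z^n$. Put two points in the same class if they belong to exactly the same cubes. This is a bounded partition, and its $\rho$-boundary $\partial$ is contained in $\bigcup_zS_z$.

Fix $k$ and choose orthonormal bases of all the spaces $\cH_a(x)$ and $\cH_g(y)$. Label each basis vector of $\cH_a(x)$, $x\in\partial$, by some $z$ with $x\in S_z$. It suffices to map these vectors injectively to basis vectors of $\cH_g$, so that those labelled $z$ go into $\cH_g(Q(z,3\Lambda))$. Indeed, such an injection moves sites by at most $5\Lambda$, and the unused vectors give $N_h$.

If $Q(z,3\Lambda)$ contains a site $y$ with $g(y)=\infty$, send all vectors labelled $z$ to that site. This can be done injectively for all such $z$ at once. By \eqref{shell}, only finitely many vectors remain, and their permitted targets lie over sites where $g$ is finite. Each site belongs to at most $7^n$ of the cubes $Q(z,3\Lambda)$. Hence, for any set $Z$ of remaining labels, \eqref{shell} gives
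\[
\sum_{z\in Z}a(S_z)\le g\Bigl(\bigcup_{z\in Z}Q(z,3\Lambda)\Bigr).
\]
Hall's marriage theorem now provides the injection.
\end{proof}

\begin{thm}\label{Tcancel}
Let $T$ be an admissible family with lattice model $N_m$. If $T\oplus N_a$ is trivial for some $a\prec m$, then $T$ is trivial.
\end{thm}

\begin{proof}
Let $M$ be as in Lemma \ref{Lsparse}. Go through the finite support of $m$ in order of decreasing $m$. Put a point into $G$ unless it is within $\ell^\infty$-distance $M$ of a point already chosen. Then $g=m1_G$ satisfies $m\prec g$, and $T\sim N_g\oplus T'$ by Lemma \ref{Lsparse}.

Put $a'=a+g$. Then $a'\prec g$ and $T'\oplus N_{a'}$ is trivial. Take $\rho$ from Lemma \ref{Lwall} for this family, and then take the partition from Lemma \ref{Lhall}. We obtain
\[
T\sim T'\oplus N_g\sim(T'\oplus N_{a'1_\partial})\oplus N_h,
\]
and the family in parentheses is trivial by Lemma \ref{Lwall}.
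\end{proof}

\section{Multiple self-adjoint operators}

We use the $K$-theory of $C^*$-algebras over $\F$, indexed so that $K_i(C_0(\R^d)\otimes A)=K_{i+d}(A)$. For $\sigma$-unital $A$ we identify $K_{-n}(A)$ with $KK(\F,A\otimes\Cl_n)$. A \emph{normalizing function} is a continuous odd function $\chi:\R\to[-1,1]$ with limit $1$ at $+\infty$. Besides exactness, continuity and homotopy invariance, we need the following three results.

\begin{enumerate}
\item[(K1)] Bott periodicity \cite{Kas}. The function $\lambda\mapsto\chi(-\sum_j\lambda_j\gamma_j)$ defines a class in $K_{-n}(C_0(\R^n))$, and multiplication by it is an isomorphism $K_0(A)\to K_{-n}(C_0(\R^n)\otimes A)$.
\item[(K2)] Connes' Thom isomorphism \cite{Co}. For a continuous action of $\R$ on a complex $C^*$-algebra $A$, one has $K_i(A\rtimes\R)\cong K_{i+1}(A)$. By iteration, $K_*(A)=0$ implies $K_*(A\rtimes\R^n)=0$.
\item[(K3)] For a real $C^*$-algebra $A$ there is a natural long exact sequence
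\[
\cdots\to K_{i-1}(A)\xrightarrow{\ \eta\ }K_i(A)\to K_i(A_\C)\to K_{i-2}(A)\to\cdots
\]
with $\eta^3=0$ (see \cite{BK} and \cite[Section 3]{BLR}). In particular, $K_*(A_\C)=0$ implies $K_*(A)=0$.
\end{enumerate}

Fix an admissible family $T$, and keep the notation $X$, $m$, $v$, $p$, $P_t(\lambda)$ of Section 2. Write $\Gamma^d=\Gamma^d_1$ and $\Gamma=\Gamma_1$.

\begin{df}
Let $\cA\subset\prod_kB(\cH_m^k)$ be the norm closure of the Lipschitz operators on $X$. For a closed $\Z^n$-invariant set $Z\subset\R^n$, let $J(Z)$ be the $C^*$-algebra of bounded uniformly continuous maps $b:Z\to\prod_kB(\cH_m^k)$ such that
\[
\lim_{t\to\infty}\ \sup_{\lambda\in Z}\|b(\lambda)-P_t(\lambda)b(\lambda)P_t(\lambda)\|=0.
\]
It has the strictly positive element $\lambda\mapsto(1+|X-\lambda|^2)^{-1}$, and $\cA$ acts on it by multipliers by Lemma \ref{Lbasic}(2). Put $J=J(\R^n)$ and $B=J(\Z^n)$.
\end{df}

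Note that $D_X(\lambda)^2=|X-\lambda|^2\otimes1$. The cycle in the next lemma is the $n$-dimensional form of the Thom element of Fack and Skandalis \cite{FS}.

\begin{lem}\label{Lthom}
For a projection $e\in M_l(\cA)$, let $\theta[e]$ be the class of $\bigl(eJ^l\otimes\Cl_n,\ e\chi(D_X)e\bigr)$. This defines an isomorphism $\theta:K_0(\cA)\to K_{-n}(J)$, independent of the normalizing function $\chi$.
\end{lem}

\begin{proof}
When $\F=\C$, the subscript $\C$ and the remarks on real forms below should be ignored.

The formula $\alpha_\xi(a)=e^{i\xi\cdot X}ae^{-i\xi\cdot X}$ defines a continuous action of $\R^n$ on $\cA_\C$. The covariant representation $(a,\,e^{i\xi\cdot(X-\lambda)})$ on $L^2(\R^n,\bigoplus_k(\cH^k_m)_\C)$ is unitarily equivalent to the regular representation, by the Fourier transform. So it identifies $\cA_\C\rtimes\R^n$ with the closed span of the maps $\lambda\mapsto af(X-\lambda)$, where $a\in\cA_\C$ and $f\in C_0(\R^n)$.

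This span is contained in $J_\C$. To see that it is all of $J_\C$, it suffices to consider $b\in J_\C$ with $b(\lambda)=P_t(\lambda)b(\lambda)P_t(\lambda)$ for a fixed $t$, since continuous cutoffs show that such elements are dense. Define $c(s)$ by $c(s)_{xy}=b(y-s)_{xy}$. It has propagation at most $2t$ and vanishes for $|s|_\infty>t$. By \eqref{band}, $c$ is a continuous map into $\cA_\C$. Using a partition of unity, approximate $c$ uniformly by a finite sum $\sum_ic(s_i)f_i(s)$. Since $b(\lambda)_{xy}=c(y-\lambda)_{xy}$, \eqref{band} shows that $\sum_ic(s_i)f_i(X-\lambda)$ approximates $b(\lambda)$ uniformly. Thus $J_\C=\cA_\C\rtimes\R^n$.

Now let $A$ be any unital $C^*$-algebra over $\F$ with a continuous action $\beta$ of $\R^n$ on $A_\C$. In the real case assume that $\overline{\beta_\xi(a)}=\beta_{-\xi}(\bar a)$, as holds for $\alpha$. Let $Y=(Y_1,\dots,Y_n)$ generate the implementing unitary group in the crossed product. Let $\widehat A$ be the closed $\F$-linear span of the elements $af(Y)$, with $a\in A$ and $f\in C_0(\R^n)$ real. This is the crossed product if $\F=\C$, and a real form of it if $\F=\R$. The operator $D=\sum_jY_j\otimes\gamma_j$ satisfies $(1+D^2)^{-1}\in\widehat A$, and its commutators with smooth elements of $A$ lie in $A\otimes\Cl_n$. So $\chi(D)$ is a Kasparov cycle, whose class does not depend on $\chi$. It defines a map $\theta_A:K_0(A)\to K_{-n}(\widehat A)$, natural for equivariant surjections. For $(\cA,\alpha)$ this is $\theta$. For the trivial action it is the isomorphism in (K1).

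Take $A=C([0,1],\cA)$, with the action $\alpha_{t\xi}$ on the fibre at $t$. The evaluations at $t=0$ and $t=1$ have contractible kernels. By (K2), (K3) and exactness of crossed products, they induce isomorphisms on the $K$-theory of $\widehat A$ as well as on that of $A$. The map $\theta$ is an isomorphism at $t=0$, and hence at $t=1$.
\end{proof}

\begin{df}
The \emph{index} $\ind(T)\in K_{-n}(J(\Gamma))$ is the image of $\theta[p]$ under restriction to $\Gamma$.
\end{df}

\begin{lem}\label{LB}
$K_{-i}(B)=0$ for $0<i<\kappa$.
\end{lem}

\begin{proof}
The algebra $B$ is the closure of the increasing union of the algebras
\[
B_t=\prod_k\prod_{x\in\Z^n}B\bigl(P_t(x)\cH_m^k\bigr),\qquad t=0,1,2,\dots.
\]
The product of the infinite dimensional factors has zero $K$-theory, by the Eilenberg swindle. So it suffices to treat a product $A$ of matrix algebras over $\F$. If $\F=\C$, every unitary over $A$ is an exponential, and hence $K_{-1}(A)=0$.

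Let $\F=\R$. Every quaternionic unitary matrix is the exponential of a skew-adjoint matrix of norm at most $\pi$. Hence $K_{-3}(A)\cong K_1(A\otimes\mathbb H)=0$. By (K3), $K_{-2}(A)$ embeds in $K_{-2}(A_\C)\cong K_0(A_\C)$. Elements of the last group are determined by their images in the individual factors, since projections are classified by rank. By naturality and $K_{-2}(\R)=0$, we get $K_{-2}(A)=0$. Then, by (K3) again, $K_{-1}(A)$ embeds in $K_{-1}(A_\C)=0$.
\end{proof}

\begin{lem}\label{Lker}
If $\ind(T)=0$, then $[p]=[e']-[e]$ in $K_0(\cA)$ for some matrix projections $e,e'$ over $\cA$ which commute with $X$.
\end{lem}

\begin{proof}
For $y\in\Z^n$ let $\tau_y$ be the automorphism $b\mapsto b(\cdot+y)$ of $B$. Sending $b$ to $f(s)=(b(x+s))_{x\in\Z^n}$ identifies $J(Z)$ with
\[
\{f\in C(Z,B):f(s+y)=\tau_yf(s)\text{ for all }y\in\Z^n\}.
\]
This is the algebra of sections over $Z/\Z^n$ of a locally trivial bundle on the torus with fibre $B$. So the restriction $J(\Gamma^d)\to J(\Gamma^{d-1})$ is onto, and its kernel is a finite sum of copies of $C_0(\R^d)\otimes B$. By Lemma \ref{LB}, it is injective on $K_{-n}$ for $n-\kappa<d<n$. Hence $\theta[p]$ restricts to zero on $\Gamma^{n-1}$. It therefore comes from the ideal $I=C_0(U)\otimes B$ of $J$, where $U=(-\frac12,\frac12)^n$. By (K1), $\theta[p]$ lies in the image of
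\[
\iota:K_0(B)\xrightarrow{\ \text{Bott}\ }K_{-n}(I)\to K_{-n}(J).
\]

We compute this image. The group $K_0(B)$ is generated by projections $q=(q_x)$ in the algebras $M_l(B_t)$. Since $\rank q_x\le l\sum_{|y|_\infty\le t}m(x+y)$, we can write $\rank q_x=\sum_{|y|_\infty\le t}r_{x,y}$ with $r_{x,y}\le l\,m(x+y)$. Thus $[q]$ is a finite sum of translates $[\tau_y\hat e]$ of classes of projections $\hat e\in M_l(B_0)$. Translations of $J$ are homotopic to the identity, so $\iota[\tau_y\hat e]=\iota[\hat e]$. The image of $\iota$ is therefore generated by the classes $\iota[\hat e]$ with $\hat e\in M_l(B_0)$.

Such an $\hat e$ is a collection of projections $e_x$ on the spaces $\cH_m(x)^l$. Put $e=\bigoplus_xe_x\in M_l(\cA)$, which commutes with $X$. We claim that $\theta[e]=\iota[\hat e]$. Choose $\chi$ equal to $1$ on $[\frac12,\infty)$. Then $1-\chi(D_X)^2\in I$, so $\theta[e]$ is the image of the class of $(eI^l\otimes\Cl_n,\chi(D_X))$ in $K_{-n}(I)$. At a point $\lambda=x+s$ with $x\in\Z^n$ and $s\in U$, the operator $\chi(D_X(\lambda))$ equals $\chi(-\sum_js_j\gamma_j)$ on the range of $e_x$, and is unitary on the range of $e-e_x$. So this cycle is the sum of the Bott cycle of $\hat e$ and a degenerate cycle. This proves the claim. The lemma follows because $\theta$ is injective.
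\end{proof}

\begin{lem}\label{Lpert}
Let $\chi$ be a normalizing function. The map $D\mapsto\chi(D)$ is uniformly norm continuous on bounded self-adjoint operators. Moreover, for each $C$,
\[
\lim_{t\to\infty}\ \sup_{\|D'-D\|\le C}\bigl\|(\chi(D')-\chi(D))\,1_{(t,\infty)}(|D|)\bigr\|=0,
\]
where the supremum is over all pairs $D,D'$ of bounded self-adjoint operators.
\end{lem}

\begin{proof}
Let $\chi_0(x)=x(1+x^2)^{-1/2}$ and write $\tau=(1+s^2)^{1/2}$. Then
\[
\chi_0(D')-\chi_0(D)=\frac1\pi\int_0^\infty\sum_\pm(D'\pm i\tau)^{-1}(D-D')(D\pm i\tau)^{-1}\,ds.
\]
This has norm at most $\|D'-D\|$. On the range of $1_{(t,\infty)}(|D|)$ its norm is at most $\frac{2C}\pi\int_0^\infty\tau^{-1}(\tau^2+t^2)^{-1/2}ds$, which tends to $0$. Both assertions also hold for the functions $(x-z)^{-1}$, $z\notin\R$, by the resolvent identity. These span a dense subspace of $C_0(\R)$, and $\chi-\chi_0\in C_0(\R)$.
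\end{proof}

\begin{thm}\label{TK}
For an admissible family $T$ the following are equivalent.
\begin{enumerate}
\item[(1)] $\sup_k\Delta(T^k)<\infty$.
\item[(2)] There is $L$ such that every $T^k$ is $L$-gapped at scale $1$.
\item[(3)] $\ind(T)=0$ in $K_{-n}(J(\Gamma))$.
\end{enumerate}
\end{thm}

\begin{proof}
(1)$\Rightarrow$(2). Choose a commuting family $S$ at bounded distance from $T$, with joint spectrum in $\Z^n$. Then $F=D_S$ is $1$-Lipschitz in $\lambda$, and $F(\lambda)^2=|S-\lambda|^2\ge1/4$ on $\Gamma$.

(2)$\Rightarrow$(3). Let $F$ be as in \eqref{gap}, and put
\[
F'(\lambda)=vF(\lambda)v^*+(1-p)D_X(\lambda)(1-p),\qquad\lambda\in\Gamma.
\]
This is odd, self-adjoint and Lipschitz in $\lambda$. Since $v$ is a Lipschitz operator, $F'(\lambda)-D_X(\lambda)$ is bounded uniformly in $\lambda$. Also $1-P_t(\lambda)\le1_{(t,\infty)}(|D_X(\lambda)|)$. So Lemma \ref{Lpert} gives
\[
\chi(F')-\chi(D_X)\in J(\Gamma)\otimes\Cl_n.
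\]
Hence $\ind(T)$ is represented by the operator $p\chi(F')p=v\chi(F)v^*$ on $pJ(\Gamma)\otimes\Cl_n$. If $\chi=1$ on $[1/L,\infty)$, this is a self-adjoint unitary, and the cycle is degenerate.

(3)$\Rightarrow$(1). Take $e$ and $e'$ from Lemma \ref{Lker}. After adding the same identity matrix to both, there is a partial isometry $u$ over $\cA$ with $u^*u=p\oplus e$ and $uu^*=e'$. Choose a Lipschitz $u'$ with $\|u-u'\|<1/2$. Then $e'u'(p\oplus e)$ is an invertible Lipschitz operator between the corresponding compressions of direct sums of copies of $X$. The compression to $e'$ is a lattice family. If $e\in M_l(\cA)$, the compression to $e$ is a lattice family $N_a$ with $a\le lm$. Since $T\sim pXp$, the family $T\oplus N_a$ is trivial. By Theorem \ref{Tcancel}, so is $T$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{Tmain}]
(i) Rounding the joint spectrum of a commuting approximant gives a commuting tuple $S$ with joint spectrum in $r\Z^n$ and $\|S-T\|\le r$. Then $F=D_S$ is $1$-Lipschitz, $\|F-D_T\|\le nr$, and $F^2\ge r^2/4$ on $\Gamma_r$.

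(ii) Replacing $T$ by $T/r$, we may take $r=1$. If there were no constant $C(n,L)$, there would be tuples $T^k$ with $\dt(T^k)\le1$, each $L$-gapped at scale $1$, such that $\Delta(T^k)\to\infty$. This contradicts Theorem \ref{TK}.
\end{proof}

The next proof needs only Section 2. It uses Pe{\l}czy\'nski's decomposition method.

\begin{proof}[\bf Proof of Theorem \ref{Tess}]
Let $R_n$ be the constant $R_0$ of Lemma \ref{Ldil} for the bound $\dt\le1$. By scaling we may take $r=R_n$, so that $\dt(T)\le1$. It suffices to show that $\Delta(T^k)-s_k$ is bounded above for any sequence of such tuples $T^k$ and numbers $s_k$.

Let $X$ be the lattice model with $R=R_n$, and write $X^\infty$ for the sum of countably many copies of $X$. By Lemmas \ref{Ldil} and \ref{Lbasic}, $X\sim T\oplus T''$ for some $T''$. Hence
\[
T\oplus X^\infty\sim T\oplus T^\infty\oplus(T'')^\infty\sim X^\infty.
\]
The joint eigenvalues of $X^\infty$ lie in $\sigma_r(T)$. Move each of them by at most $s$ to a point of $\sigma_r^{\rm ess}(T)$. This gives a commuting family $Y$ with $\|Y-X^\infty\|\le s$.

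Let $G$ be a maximal subset of the joint spectrum of $Y$ whose points are more than $M$ apart. In Lemma \ref{Lsparse} we have $g=\infty$ on $G$, so $N_g\sim Y$ and $T\sim Y\oplus T'$. Since $Y\oplus Y$ is unitarily equivalent to $Y$, it follows that $T\sim T\oplus Y$. Therefore
\[
\Delta(T)\le\Delta(T\oplus Y)+O(1)\le s+\Delta(T\oplus X^\infty)+O(1)\le s+O(1).\qedhere
\]
\end{proof}

\begin{rem}\label{Rlin}
We check that Theorem \ref{Tess} contains \cite[Theorem 1.1]{Lin24}. Let $\|T_j\|\le1$ and $\eta=\ep/8\le1/2$. Let $\vartheta$ be the trapezoidal function equal to $1$ on $[-\frac34,\frac34]$ and to $0$ outside $(-1,1)$, and put $\Theta_x(T)=\prod_j\vartheta((T_j-x_j)/\eta)$. The $\eta$-synthetic spectrum is the union of the closed $\eta$-balls about those points $x$ of a fixed $\eta/2$-dense grid in $[-1,1]^n$ for which $\|\Theta_x(T)\|\ge1-\eta$. The essential version uses the essential norm. Suppose that the two sets are within Hausdorff distance $\eta$. Let $r=c\eta^2$, with $c$ small depending on $n$, and assume $\dt(T)\le(r/R_n)^2$.

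Let $\lambda\in\sigma_r(T)$. Choose a unit vector $\xi$ with $\|\,|T-\lambda|\xi\|\le r$, and a grid point $x$ within $\eta/2+r$ of $\lambda$. Each factor of $\Theta_x(T)$ moves $\xi$ by at most $8r/\eta$, so $\|\Theta_x(T)\|\ge1-\eta$. By hypothesis, there is $x'$ within $2\eta$ of $x$ such that $\Theta_{x'}(T)$ has essential norm at least $1/2$.

Rescaling Lemma \ref{Ldil} gives an isometry $v$ with $\|X_jv-vT_j\|=O(r)$, where $X$ is commuting with finite spectrum, and its eigenvalues of infinite multiplicity lie in $\sigma_r^{\rm ess}(T)$. Approximating $\vartheta$ by a smooth function, we get $\|\Theta_{x'}(T)-v^*\Theta_{x'}(X)v\|<1/2$ for small $c$. So $\Theta_{x'}(X)$ is not compact, and $Q(x',\eta)$ meets $\sigma_r^{\rm ess}(T)$. Theorem \ref{Tess} now applies with $s=4\eta$ and gives $\Delta(T)\le4\eta+C_nr<\ep$.
\end{rem}

\section{Triples of operators and the real case}

When $n\le\kappa+1$, the set $\Gamma_r$ is empty, discrete or a graph, and condition \eqref{gap} can be checked by hand. If $n=\kappa$, put $\mathbb K=\C$ and $(e_1,e_2)=(1,i)$ in the complex case. In the real case put $\mathbb K=\mathbb H$ and let $e_1,\dots,e_4$ be its standard basis.

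\begin{prop}\label{Plow}
If $n<\kappa$, then $\Delta(T)\le C\dt(T)^{1/2}$. If $n=\kappa$, put $A(\lambda)=\sum_j(T_j-\lambda_j)\otimes e_j$, and let $GL$ be the group of invertible elements of $B(H)\otimes_\F\mathbb K$. Then
\[
\Delta(T)\le C\Bigl(\sup_\lambda\dist(A(\lambda),GL)+\dt(T)^{1/2}\Bigr).
\]
\end{prop}

For $\F=\C$ and $n=2$ this is the theorem of \cite{KS} for $B(H)$.

\begin{proof}
If $n<\kappa$, then $\Gamma_r$ is empty and Theorem \ref{Tmain}(ii) applies to every $r>\dt(T)^{1/2}$.

Let $n=\kappa$. The map $\gamma_j\mapsto\left(\begin{smallmatrix}0&\bar e_j\\e_j&0\end{smallmatrix}\right)$ identifies $\Cl_n$ with $M_2(\mathbb K)$, the odd part being off-diagonal. So an odd self-adjoint element is determined by its lower left entry, and for $D_T(\lambda)$ this entry is $A(\lambda)$. Let $r$ exceed the quantity in parentheses. For each vertex $\lambda\in\Gamma_r$, choose an invertible $A'$ within $r$ of $A(\lambda)$, with polar decomposition $A'=W|A'|$. Let $F(\lambda)$ have lower left entry $W(|A'|+r)$. Then $\|F-D_T\|\le2r$ and $F^2\ge r^2$. Distinct vertices are at least $r$ apart, so $F$ is $5$-Lipschitz. Apply Theorem \ref{Tmain}(ii) with $L=8$.
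\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{Treal}]
The estimate follows from Proposition \ref{Plow}, because invertible quaternionic matrices are dense. If the $T_j$ are contractions, truncating the approximants to $[-1,1]$ at most doubles the error. So the Halmos number is at least $4$. It is at most $4$ by \cite{BLR}.
\end{proof}

For complex triples we must also extend $F$ over edges.

\begin{lem}\label{Ledge}
For each $C_0$ there is $C_1$ with the following property. Let $F_0,F_1$ be bounded self-adjoint operators on a complex Hilbert space with $F_0^2,F_1^2\ge1$ and $\|F_1-F_0\|\le C_0$. Suppose that either
\begin{enumerate}
\item[(a)] they are joined by a continuous self-adjoint path $F_t$ with $F_t^2\ge1$ and $\|F_t-F_0\|\le C_0$, or
\item[(b)] the space is finite dimensional and they have the same signature.
\end{enumerate}
Then they are joined by a $C_1$-Lipschitz self-adjoint path $G_t$, $0\le t\le1$, with $G_t^2\ge1$.
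\end{lem}

\begin{proof}
Let $\Pi_t=1_{(0,\infty)}(F_t)$, where in case (b) only $t=0,1$ are considered. By Lemma \ref{Lpert} there is $s=s(C_0)$ such that $E=1_{[-s,s]}(F_0)$ satisfies $\|(\Pi_t-\Pi_0)(1-E)\|\le1/20$. Since $E$ commutes with $\Pi_0$, the operator $E\Pi_tE+(1-E)\Pi_0$ is within $1/10$ of $\Pi_t$. Its spectral projection for $(\frac12,\infty)$ has the form $q_t+(1-E)\Pi_0$ with $q_t\le E$, and is within $1/5$ of $\Pi_t$. Note that $q_0=E\Pi_0$.

The projections $q_0$ and $q_1$ are unitarily equivalent on the range of $E$. This follows from continuity in case (a), and from equality of ranks in case (b). So $q_1=e^{ih}q_0e^{-ih}$ for a self-adjoint $h=EhE$ with $\|h\|\le\pi$. We have $\|[h,F_0]\|\le2\pi s$. Thus the path $e^{ith}F_0e^{-ith}$ has length at most $2\pi s$, and it ends at an operator $G$ with
\[
\|\sgn G-\sgn F_1\|\le\tfrac12,\qquad\|G-F_1\|\le M:=C_0+2\pi s.
\]
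Continue along the three line segments joining
\[
G,\qquad G+2M\sgn G,\qquad F_1+2M\sgn F_1,\qquad F_1.
\]
The square is at least $1$ on the first and third segments. The second has length at most $2M$ and starts at an operator of modulus at least $2M+1$, so the same holds there.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{Ttriple}]
Let $S$ be a commuting triple. Then $\|\cL_S(\lambda)-\cL_T(\lambda)\|\le3\|S-T\|$. After an arbitrarily small perturbation, $S$ has finite joint spectrum disjoint from a given $\Gamma_r^1$, and then $\cL_S$ is invertible on $\Gamma^1_r$. So $\nu(T)\le3\Delta(T)$. For matrices the spectrum of $\cL_S(\lambda)$ is symmetric about $0$, so Weyl's inequality gives $\mu(T)\le3\Delta(T)$.

For the upper bounds, identify $\Cl_3$ with $M_2(\C)\oplus M_2(\C)$ by $\gamma_j\mapsto(\sigma_j,-\sigma_j)$. The odd self-adjoint elements of $B(H)\otimes\Cl_3$ become the pairs $(F,-F)$ with $F=F^*$, and $D_T$ corresponds to $\cL_T$. By scaling and Theorem \ref{Tmain}(ii), it suffices to show that $T$ is $L$-gapped at scale $1$, for an absolute constant $L$, whenever $\nu(T)<1$ or $\mu(T)<1$.

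If $\nu(T)<1$, choose a continuous invertible self-adjoint $F'$ on $\Gamma^1_1$ within $1$ of $\cL_T$, and put $F=F'+\sgn F'$. If $\mu(T)<1$, define $F$ at each vertex $\lambda$ as follows. Choose $c\in[\mu_d(\lambda),\mu_{d+1}(\lambda)]$ with $|c|\le1$. In $\cL_T(\lambda)-c$, lower the first $d$ eigenvalues by $1$ and raise the last $d$ by $1$. The result $F(\lambda)$ has signature zero.

In both cases $F^2\ge1$ and $\|F-\cL_T\|\le2$. Lemma \ref{Ledge} applies to every edge with $C_0=5$. It gives a map $G$ on $\Gamma^1_1$ with $G^2\ge1$ and $\|G-\cL_T\|\le C_1+3$, which is $C_1$-Lipschitz on each edge. The path metric of $\Gamma^1_1$ is comparable to the Euclidean metric, so $G$ satisfies \eqref{gap}.
\end{proof}

Recall the Bott index of almost commuting unitary matrices $U,V$ (see \cite{EL,HL}). One takes a smooth map $f:\mathbb T^2\to\R^3\setminus\{0\}$ of degree one, substitutes $U,V$ into $\sum_jf_j\sigma_j$ to obtain a Hermitian matrix, and takes half the signature. Any two choices of $f$ are homotopic, so they give the same integer once the commutator is small enough.

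\begin{cor}\label{Cunit}
There are absolute constants $\dt_0>0$ and $C$ with the following property. If $U,V$ are unitary matrices with $\dt=\|UV-VU\|\le\dt_0$ and zero Bott index, then there are commuting unitaries $U',V'$ with $\|U-U'\|,\|V-V'\|\le C\dt^{1/2}$.
\end{cor}

\begin{proof}
Define a triple by $T_1+iT_2=(2+\operatorname{Re}V)U$ and $T_3=\operatorname{Im}V$. For scalars, these formulas embed $\mathbb T^2$ as a torus $\Sigma\subset\R^3$. Put $q(x)=(|x|^2-5)/4$ and $P(x)=q(x)^2+x_3^2-1$. Then $\dt(T)=O(\dt)$, $P(T)=O(\dt)$, and
\begin{equation}\label{UV}
V=q(T)+iT_3+O(\dt),\qquad U=(2+q(T))^{-1}(T_1+iT_2)+O(\dt).
\end{equation}
With $t=(x_1^2+x_2^2)^{1/2}$ we have $16P(x)=((t-2)^2+x_3^2-1)((t+2)^2+x_3^2-1)$. Hence $|P(x)|\ge\frac3{16}\dist(x,\Sigma)$.

We have $\cL_T(\lambda)^2=|T-\lambda|^2\otimes1+O(\dt)$. So if $\cL_T(\lambda)$ is singular, there is a unit vector $\xi$ with $\|(T_j-\lambda_j)\xi\|=O(\dt^{1/2})$ for all $j$, and then $P(\lambda)=O(\dt^{1/2})$. Thus $\cL_T$ is invertible outside an $O(\dt^{1/2})$-neighbourhood of $\Sigma$. The complement of this neighbourhood has two components, and the signature is constant on each. It is zero on the unbounded one, as we see by letting $\lambda\to\infty$. At the inner point $(2,0,0)$ it is twice the Bott index, up to sign, and so is also zero.

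The eigenvalues of $\cL_T(\lambda)$ are $1$-Lipschitz in $\lambda$. Therefore $\mu(T)=O(\dt^{1/2})$, and Theorem \ref{Ttriple} gives a commuting triple $S$ with $\|S-T\|=O(\dt^{1/2})$. Since $P(S)=O(\dt^{1/2})$, we may move the joint eigenvalues of $S$ onto $\Sigma$ at the same cost. Define $U'$ and $V'$ from $S$ by the main terms in \eqref{UV}.
\end{proof}

\section{Epilogue}

We end with the basic example behind Mumford's question. For a Hermitian matrix $A\in M_d(\C)$, let
\[
\bar A_k=\frac1k\sum_{i=1}^k1^{\otimes(i-1)}\otimes A\otimes1^{\otimes(k-i)}
\]
be its average over $k$ spins. Ogata \cite{Og} proved that these observables can be approximated by commuting ones as $k\to\infty$.

\begin{thm}\label{Togata}
Let $d\ge2$. For every $k$ there is a real linear map $A\mapsto S_k(A)$, whose values are mutually commuting Hermitian operators on $(\C^d)^{\otimes k}$, such that
\[
\|S_k(A)-\bar A_k\|\le C_d\,k^{-1/2}\|A\|
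\]
for all Hermitian $A$. Here $C_d$ depends only on $d$, and the order $k^{-1/2}$ cannot be improved.
\end{thm}

The proof combines Theorem \ref{Tcancel} with a telescoping argument of the kind used in absorption theorems. As in \cite{Og}, multiplicities are controlled by entropy.

\begin{proof}
Let $n=d^2-1$, and let $A_1,\dots,A_n$ be a Hilbert--Schmidt orthonormal basis of the traceless Hermitian matrices. Let $T^k_j$ be $k^{1/2}$ times the average of $A_j$. This family is admissible, and the upper bound follows once we show that it is trivial. Take its lattice model $X=N_m$ with $R\ge R_0$ and $R^2\ge5n$. Write $[z]$ for a nearest lattice point to $z\in\R^n$.

\emph{Step 1: multiplicities.} Let $\Omega$ be the convex set of $z\in\R^n$ for which $\varrho_z=d^{-1}+k^{-1/2}\sum_jz_jA_j$ is positive. Put $\Phi(z)=-k\tr(\varrho_z\log\varrho_z)$. In the state $\varrho_z^{\otimes k}$, the observable $T_j$ has mean $z_j$ and variance at most $1$. Pinsker's inequality $\tr\varrho(\log\varrho-\log\varrho')\ge\frac12\|\varrho-\varrho'\|_1^2$ shows that $\Phi(z)+|z|^2/2$ is concave. This function has a critical point at $0$. Hence
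\begin{equation}\label{conc}
\Phi(tz)-\Phi(z)\ge\tfrac12\bigl(|z|^2-|tz|^2\bigr),\qquad z\in\Omega,\ 0\le t\le1.
\end{equation}

If $m(y)>0$, the state $E(y)/m(y)$ is permutation invariant and has entropy $\log m(y)$. Its one-site marginal is $\varrho_z$, where $z$ is the mean of $T$ in this state. By subadditivity of entropy,
\begin{equation}\label{upper}
m(y)\le e^{\Phi(z)}\quad\text{for some }z\in\Omega\text{ with }|z-y|\le R.
\end{equation}

Conversely, let $w\in\Omega$ and $\varsigma=\varrho_w^{\otimes k}$. Since $\tr(\varsigma|T-[w]|^2)\le5n/4$, we have $\tr(\varsigma E([w]))\ge3/4$. Choose $c=c(d)$ with $t\log^2(dt)\le\frac14c^2(t-1/d)^2$ on $(0,1]$. Then $-\log\varsigma$ has mean $\Phi(w)$ and variance at most $\frac14c^2|w|^2$ in the state $\varsigma$. By Chebyshev's inequality, the eigenvalues of $\varsigma$ exceeding $e^{-\Phi(w)+c|w|}$ have sum at most $1/4$. Therefore
\begin{equation}\label{lower}
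m([w])\ge\tfrac12e^{\Phi(w)-c|w|}.
\end{equation}

\emph{Step 2: telescoping.} For $t\ge0$ let $f_t(x)=(|x|-t)_+\,x/|x|$, with $f_t(0)=0$. These maps are $1$-Lipschitz, and $|f_t(x)-f_{t'}(x)|\le|t-t'|$.

Choose a self-adjoint $p'$ of finite propagation within $1/8$ of $p$, and let $e=1_{(1/2,\infty)}(p')$. By \eqref{band} and the Cauchy integral formula, the commutators of $e$ with the members of $f_t(X)$ are bounded uniformly in $t$. Since $\|e-p\|\le1/4$, Lemma \ref{Lbasic}(1) applied to $ev$ gives $T\sim eXe$.

Put $Y_i=ef_i(X)e$ and $Y_i'=(1-e)f_i(X)(1-e)$. Choose an integer $I=I(k)\ge1$ with $f_I(X)=0$, and let $Z=\bigoplus_{i=1}^If_i(X)$. Then
\[
T\oplus Z\sim Y_0\oplus\bigoplus_{i=1}^I(Y_i\oplus Y_i')\sim\bigoplus_{i=1}^I(Y_{i-1}\oplus Y_i')\oplus Y_I\sim Z\oplus Y_I,
\]
and $Y_I=0$. Rounding the joint spectrum of $Z$, we see that $T\oplus N_a$ is trivial, where
\[
a(x)=\sum_{i=1}^I\ \sum_{y\in\Z^n:\ [f_i(y)]=x}m(y).
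\]

\emph{Step 3: cancellation.} Suppose that $m(y)>0$ and $x=[f_i(y)]\ne0$, so that $|y|>i$. Take $z$ from \eqref{upper} and put $w=f_{i+c}(z)\in\Omega$. Then $|[w]-x|\le R+c+\sqrt n$. If $w\ne0$, then $|z|=|w|+i+c$. If $w=0$, we use $|z|\ge(i-R)_+$. In both cases \eqref{conc} gives
\[
\Phi(w)-c|w|\ge\Phi(z)+\tfrac12(i-R)_+^2.
\]
By \eqref{upper} and \eqref{lower}, $m(y)\le2e^{-(i-R)_+^2/2}\,m([w])$. For given $x$ and $i$ there are at most $(2i+3)^n$ such points $y$. Summing over $i$, we obtain $a1_{\{x\ne0\}}\prec m$.

Apply Lemma \ref{Lwall} to the partition consisting of $Q(0,\rho)\cap\Z^n$ and singletons. Its $\rho$-boundary $\partial$ does not contain $0$. So $T\oplus N_{a1_\partial}$ is trivial and $a1_\partial\prec m$. By Theorem \ref{Tcancel}, $T$ is trivial.

\emph{Step 4: optimality.} Place the Pauli matrices in a corner of $M_d(\C)$. Suppose that their averages $\bar\sigma_1,\bar\sigma_2,\bar\sigma_3$ are within $\ep\le1/4$ of commuting Hermitian operators. These operators have a joint unit eigenvector $\xi$, with eigenvalues $s_1,s_2,s_3$, such that $s_3\ge1-\ep$. Then $\|(\bar\sigma_j-s_j)\xi\|\le\ep$ and $\langle\bar\sigma_3\xi,\xi\rangle\ge1/2$. Since $[\bar\sigma_1-s_1,\bar\sigma_2-s_2]=(2i/k)\bar\sigma_3$, we get $1/k\le2\ep^2$.
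\end{proof}

\begin{rem}
The constant in Theorem \ref{Tmain}(ii) comes from an argument by contradiction, and we have no numerical bound for it. For complex $n\ge4$ and real $n\ge5$, we have not reduced the criterion to numerical invariants such as $\mu(T)$. We have also not treated the Hilbert module versions considered in \cite{Lin24}.
\end{rem}

\end{document}
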